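\documentclass[reqno,centertags,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\calQ}{\mathcal{Q}}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\veps}{\varepsilon}
\DeclareMathOperator{\Real}{Re}

\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Poles in a Row of the Pad\'e Table]
{Poles in a Row of the Pad\'e Table:\\ A Proof of Gonchar's Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Gonchar's conjecture that if $m$ is fixed and one pole of the
Pad\'e approximant $[n/m]$ to a power series $f$ tends to $a\neq0$ as
$n\to\infty$, then $a$ is a singular point of $f$. The result holds with
multiplicities, and it is stable: poles that merely stay close to $a$
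force a singularity close to $a$.
\end{abstract}

\maketitle

\section{Introduction}\label{s1}

Our subject is the inverse problem for rows of the Pad\'e table, which
asks what the poles of the approximants reveal about the function being
approximated. General references are \cite{ABMS,BGM}. Let
$f=\sum_{k\geq0}c_kz^k$ be a formal power series and fix $m\geq1$. For
each $n\geq0$, there are polynomials $P_n$ and $Q_n\not\equiv0$ with
\begin{equation}\label{1.1}
\deg P_n\leq n,\qquad \deg Q_n\leq m,\qquad Q_nf-P_n=O(z^{n+m+1}).
\end{equation}
The quotient $\pi_n=P_n/Q_n$ is independent of the choice of $P_n$ and
$Q_n$, and $\{\pi_n\}_{n=0}^\infty$ is called the $m$th row. Poles will
always be finite and counted with multiplicity.

The model case is $m=1$. If $c_nc_{n+1}\neq0$, then
\begin{equation}\label{1.2}
\pi_n(z)=\sum_{k<n}c_kz^k+\frac{c_nz^n}{1-(c_{n+1}/c_n)z},
\end{equation}
so the pole is at $c_n/c_{n+1}$.

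Suppose that a pole of $\pi_n$ tends to a point $a\neq0$. The main known
facts are these:
\begin{itemize}
\item[(a)] If $m=1$, then $a$ is a singular point of $f$. This is Fabry's
ratio theorem \cite{Fab}.
\item[(b)] For any $m$, if the convergence is geometrically fast, then
$f$ is meromorphic in a disk about $0$ that contains $a$, and $a$ is a
pole of $f$. This is a theorem of Gonchar \cite{Gon}.
\item[(c)] For any $m$, if \emph{all} $m$ poles converge to nonzero
limits, at any rate, then each limit is a singular point. Suetin
\cite{Sue} proved this after partial results in \cite{VLP,VPS}. For
extensions, see Buslaev \cite{Bus86,Bus09}.
\end{itemize}

Gonchar conjectured that $a$ is a singular point with no hypothesis on
the rate and none on the other $m-1$ poles; see \cite{Gon} and the
discussions in \cite{ABMS,LZ}. As far as I know, this has been open for
every $m\geq2$. I will prove the conjecture and two stronger statements:
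\begin{itemize}
\item[(a$'$)] For every $m$, if one pole of $\pi_n$ tends to $a\neq0$,
then $f$ continues meromorphically to $\abs z<\abs a$, and $a$ is a
singular point of the continuation.
\item[(b$'$)] If $\lambda$ poles tend to $a$, then $a$ is either a pole
of order at least $\lambda$ or a singularity that is not a pole.
\item[(c$'$)] Convergence is not needed. Given $\rho>0$, there is
$\veps>0$, depending only on $m$ and $\rho$, such that a pole of $\pi_n$
within $\veps\abs a$ of $a$ for all large $n$ forces a singularity within
$2\rho\abs a$ of $a$.
\end{itemize}
The precise statements are Theorem~\ref{T5.1} and Corollary~\ref{C5.2}.

Under the hypothesis of (c), the $c_n$ obey a recursion of order $m$
whose coefficients converge. This is lost when only one pole is
controlled, since the others may wander, collide, or escape to $0$ and
$\infty$. We replace it by an idea from Simon's work \cite{Sim} on zeros
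of orthogonal polynomials on the unit circle. Simon regards the reversed
polynomials in the Szeg\H{o} recursion as given. The recursion then
becomes an inhomogeneous equation of first order, which can be summed in
either direction, and the interesting behavior occurs near one critical
circle. We regard the denominators $Q_n$ as given, and obtain such an
equation for the remainders $z^{-n}(f-\pi_n)$. Analyticity of $f$ at $a$
will bound the solution by the inhomogeneity, while a pole of $\pi_n$
near $a$ makes the inhomogeneity much smaller than the solution. These
two facts are incompatible.

Section~\ref{s2} derives the equation and treats it off the critical
circle. Section~\ref{s3} contains the main estimate, which is valid across
that circle. Section~\ref{s4} obtains the meromorphic continuation, and
Section~\ref{s5} locates the singularity. Section~\ref{s6} compares the
outcome with \cite{Fab,Sue}. The proofs use only standard facts about
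analytic and subharmonic functions.

It matters that the hypothesis is made for all large $n$. For
$f=(1+2z)/(1-z^2)$ and $m=1$, \eqref{1.2} puts the pole at $\frac12$ when
$n$ is even and at $2$ when $n$ is odd, and $f$ is regular at both points.
Such poles are the analog of the interior zeros in \cite[Section~4]{Sim},
which also converge along subsequences.

\section{Estimates Off the Critical Circle}\label{s2}

Let $\norm Q$ be the sum of the moduli of the coefficients of a
polynomial $Q$, and let $\calQ$ be the compact set of polynomials with
$\deg Q\leq m$ and $\norm Q=1$. We normalize \eqref{1.1} so that
$Q_n\in\calQ$. Throughout,
\[
p=\frac1{4m},\qquad z=e^s,\qquad s=x+iy,\qquad
\norm G_r=\sup_{\abs s\leq r}\,\abs{G(e^s)}.
\]
A constant $C$ depends only on $m$ and on any parameters shown as
subscripts. The constants implied by $O(\,\cdot\,)$ as $n\to\infty$ may
also depend on $f$.

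The polynomial $Q_nP_{n+1}-Q_{n+1}P_n$ has degree at most $n+m+1$. It
equals $Q_{n+1}(Q_nf-P_n)-Q_n(Q_{n+1}f-P_{n+1})$, so it vanishes to order
at least $n+m+1$ at $0$. This gives the classical identities
\begin{gather}
Q_nP_{n+1}-Q_{n+1}P_n=A_nz^{n+m+1},\label{2.1}\\
\pi_{n+1}-\pi_n=\frac{A_nz^{n+m+1}}{Q_nQ_{n+1}},\label{2.2}
\end{gather}
for suitable constants $A_n$. The critical circle is the one of radius
$1/\limsup\abs{A_n}^{1/n}$.

Let $h$ be a monic polynomial of degree less than $m$ with all its zeros
in $\abs z\leq2$. The equation we study is
\begin{equation}\label{2.3}
Q_{n+1}E_n-zQ_nE_{n+1}=A_nz^{m+1}h(z),\qquad n\geq0.
\end{equation}
By \eqref{2.1}, when $h=1$ it is solved by
\begin{equation}\label{2.4}
F_n=-z^{-n}P_n.
\end{equation}
If $hf$ continues analytically to a region omitting $0$, then \eqref{2.3}
is solved there by
\begin{equation}\label{2.5}
E_n=z^{-n}h\,(Q_nf-P_n).
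\end{equation}

For any solution, put $e_n=E_n/Q_n$ and
$g_n=A_nz^{m+1}h/(Q_nQ_{n+1})$. Then \eqref{2.3} reads
$e_n-ze_{n+1}=g_n$. Summing forward and backward,
\begin{align}
e_n&=z^Le_{n+L}+\sum_{j=0}^{L-1}z^jg_{n+j},\label{2.6}\\
e_n&=z^{-L}e_{n-L}-\sum_{j=1}^{L}z^{-j}g_{n-j}\qquad(L\leq n).\label{2.7}
\end{align}
We will often multiply these formulas by $Q_n$ and use that
$\abs{Q_n}$ and $\abs{z^{m+1}h}$ are at most $C$ for $\abs s\leq1$. The
next result lets us estimate the sums without knowing where the
denominators vanish.

\begin{proposition}\label{P2.1}
\begin{itemize}
\item[{\rm(i)}] If $K\geq1$, $D\subset\{\abs z\leq K\}$ is a disk of
radius $r$, and $U,V\in\calQ$, then
\begin{equation}\label{2.8}
\frac1{\pi r^2}\int_D\abs{UV}^{-p}\,d^2z\leq C_K\,r^{-1/2}.
\end{equation}
\item[{\rm(ii)}] Let $\abs{s_0}\leq\frac12$ and $0<r\leq\frac12$. Suppose
$G$ is analytic near $\{e^s\mid\abs{s-s_0}\leq r\}$ and, almost everywhere
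on this set,
\[
\abs G\leq\sum_j\frac{b_j}{\abs{U_jV_j}},
\]
where $b_j\geq0$ and $U_j,V_j\in\calQ$. Then
\begin{equation}\label{2.9}
\abs{G(e^{s_0})}\leq Cr^{-2m}\Bigl(\sum_jb_j^p\Bigr)^{1/p}.
\end{equation}
\end{itemize}
\end{proposition}

\begin{proof}
(i) Write $U=\kappa\prod'(z-\zeta)\prod''(1-z/\zeta)$, where the first
product is over the zeros with $\abs\zeta\leq2K$ and the second is over
the others. The norm is submultiplicative, so
$\abs\kappa\geq(1+2K)^{-m}$. On $\abs z\leq K$, each factor of the second
product has modulus at least $\frac12$. Treat $V$ in the same way, and
insert factors $(K/\abs z)^p\geq1$ if fewer than $2m$ zeros remain. We
obtain points $\zeta_j$ such that, on $D$,
\[
\abs{UV}^{-p}\leq C_K\prod_{j=1}^{2m}\abs{z-\zeta_j}^{-p}
\leq\frac{C_K}{2m}\sum_{j=1}^{2m}\abs{z-\zeta_j}^{-1/2}.
\]
The mean of $\abs{z-\zeta}^{-1/2}$ over $D$ is at most
$\frac43r^{-1/2}$ for every $\zeta$.

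\smallskip
(ii) The function $\abs{G(e^s)}^p$ is subharmonic, and
$\abs G^p\leq\sum_jb_j^p\abs{U_jV_j}^{-p}$ because $p\leq1$. Average over
$\abs{s-s_0}\leq r$. The exponential maps this disk one-to-one, with
Jacobian at least $e^{-2}$, into a disk of radius $er$ contained in
$\abs z\leq4$. Thus (i) gives
$\abs{G(e^{s_0})}^p\leq Cr^{-1/2}\sum_jb_j^p$.
\end{proof}

\begin{proposition}\label{P2.2}
Suppose $A_n=O(R^{-n})$ for some $R>0$. Then $f$ converges near $0$ and
continues meromorphically to $\abs z<R$. In this disk, $\pi_n\to f$ almost
everywhere, and $Qf$ is analytic for every limit point $Q$ of $\{Q_n\}$.
\end{proposition}

{\it Remarks.} 1. This is a standard use of \eqref{2.2}; compare
\cite{Gon}.

\smallskip
2. It follows that, for the solution \eqref{2.5} formed with this
continuation,
\begin{equation}\label{2.10}
e_n=\sum_{j=0}^\infty z^jg_{n+j}\qquad\text{for a.e. $z$ with }\abs z<R.
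\end{equation}
This forward sum is the counterpart of $s_n$ in \cite[Section~3]{Sim}.

\begin{proof}
Let $D$ be a disk about $0$ of radius less than $R$. By \eqref{2.2} and
\eqref{2.8},
\[
\int_D\abs{\pi_0}^p\,d^2z+
\sum_{n=0}^\infty\int_D\abs{\pi_{n+1}-\pi_n}^p\,d^2z<\infty.
\]
So $\pi_n$ converges almost everywhere on $D$, and
$\sup_n\int_D\abs{P_n}^p\,d^2z<\infty$. By subharmonicity, the $P_n$ are
locally uniformly bounded in $\abs z<R$.

Given a limit point $Q\in\calQ$, choose a subsequence along which
$Q_n\to Q$ and $P_n\to P$ locally uniformly in $\abs z<R$. Each fixed
Taylor coefficient of $P_n$ equals that of $Q_nf$ for large $n$. Hence
$P=Qf$ as formal series, so $f$ is the Taylor series of $P/Q$ at $0$.
Along the subsequence, $\pi_n\to P/Q$ almost everywhere, which identifies
the limit of the full sequence.
\end{proof}

\section{Estimates in the Critical Region}\label{s3}

The series \eqref{2.10} gives no information on the critical circle
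itself. Here we show that a solution of \eqref{2.3} that is analytic in a
full neighborhood of $z=1$, and grows slowly with $n$, is bounded by the
inhomogeneity. The bound is in a weighted norm. For an integer $N\geq2$,
set
\begin{equation}\label{3.1}
w_k=\exp\Bigl(-\frac{(k-N)^2}N\Bigr),\qquad k\geq0.
\end{equation}

\begin{proposition}\label{P3.1}
Let $0<c\leq\frac1{50}$, and let $X_k\geq0$ obey $X_k=O(e^{ck/2})$. Then,
for all large $N$,
\begin{itemize}
\item[{\rm(i)}] $w_kX_k\leq e^{cN}$ for all $k$;
\item[{\rm(ii)}] $w_kX_k\leq e^{-cN}$ if $\abs{k-N}\geq N/4$.
\end{itemize}
\end{proposition}

\begin{proof}
The expression $\frac{ck}2-\frac{(k-N)^2}N$ never exceeds
$(\frac c2+\frac{c^2}{16})N\leq\frac34cN$. If $\abs{k-N}\geq N/4$, it is at
most
\[
\frac{cN}2-\Bigl(\frac14-\frac c2\Bigr)\abs{k-N}
\leq\Bigl(\frac{5c}8-\frac1{16}\Bigr)N\leq-2cN.\qedhere
\]
\end{proof}

The next step halves the logarithm of a given bound at the price of
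shrinking the disk slightly.

\begin{proposition}\label{P3.2}
There is $u_1\geq1$, depending only on $m$, with the following property.
Let $r\leq\frac14$, and let $E_k$ be analytic solutions of \eqref{2.3}
near $\{e^s\mid\abs s\leq r\}$. Let $S>0$ and $u\geq u_1$, and suppose
\begin{equation}\label{3.2}
w_k\abs{A_k}\leq S,\qquad w_k\norm{E_k}_r\leq e^uS
\qquad\text{for all }k.
\end{equation}
If
\begin{equation}\label{3.3}
t=t(u)=4\Bigl(\frac uN\Bigr)^{1/2}+e^{-u/(48m)}
\end{equation}
obeys $4t<r$, then
\begin{equation}\label{3.4}
w_n\norm{E_n}_{r-4t}\leq e^{u/2}S\qquad\text{for }\abs{n-N}\leq N/4.
\end{equation}
\end{proposition}

\begin{proof}
Fix $n$ with $\abs{n-N}\leq N/4$, and put $\beta=2(n-N)/N$. For integers
$j\geq-n$,
\begin{equation}\label{3.5}
\frac{w_n}{w_{n+j}}=\exp\Bigl(\beta j+\frac{j^2}N\Bigr).
\end{equation}
Let $L=\lfloor Nt/2\rfloor$. Since $Nt\geq4$ and $t<\frac1{16}$, we have
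\begin{equation}\label{3.6}
\frac{Nt}4\leq L\leq\frac{Nt}2\leq n,\qquad
\frac{Lt}4\geq\frac{Nt^2}{16}\geq u.
\end{equation}

We first claim that
\begin{equation}\label{3.7}
w_n\abs{E_n(e^{s_1})}\leq e^{u/4}S
\quad\text{if }\abs{s_1}\leq r-t\text{ and }\abs{\Real s_1+\beta}\geq t.
\end{equation}
Suppose $\Real s_1+\beta\leq-t$. On the disk $\abs{s-s_1}\leq t/4$, we
have $x+\beta\leq-3t/4$. Thus, for $0\leq j\leq L$,
\[
\abs z^j\frac{w_n}{w_{n+j}}=\exp\Bigl(j(x+\beta)+\frac{j^2}N\Bigr)
\leq e^{-jt/4}.
\]
By \eqref{2.6} and \eqref{3.2}, on this disk,
\[
w_n\abs{E_n}\leq CS\biggl[\frac{e^{u-Lt/4}}{\abs{Q_{n+L}}}
+\sum_{j=0}^{L-1}\frac{e^{-jt/4}}{\abs{Q_{n+j}Q_{n+j+1}}}\biggr].
\]
The first numerator is at most $1$ by \eqref{3.6}. Also,
$\sum_{j\geq0}e^{-jpt/4}\leq C/t$. So \eqref{2.9} gives
\begin{equation}\label{3.8}
w_n\abs{E_n(e^{s_1})}\leq C_1t^{-6m}S,
\end{equation}
where $C_1$ depends only on $m$. If $\Real s_1+\beta\geq t$, then instead
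$\abs z^{-j}w_n/w_{n-j}\leq e^{-jt/4}$ on the disk for $0\leq j\leq L$, and
\eqref{2.7} leads to \eqref{3.8} in the same way. By \eqref{3.3},
$t^{-6m}\leq e^{u/8}$. Choosing $u_1\geq1$ with $C_1\leq e^{u_1/8}$ proves
\eqref{3.7}.

Now let $s_0=x_0+iy_0$ obey $\abs{s_0}\leq r-4t$. By \eqref{3.7}, we may
assume $\abs{x_0+\beta}<t$. The rectangle
\[
\abs{x+\beta}\leq t,\qquad\abs{y-y_0}\leq2t
\]
contains $s_0$ and lies within distance $3t$ of it, so it lies in
$\abs s\leq r-t$. The subharmonic function
$v(s)=\log(w_n\abs{E_n(e^s)}/S)$ is at most $u$ on the rectangle by
\eqref{3.2}, and at most $u/4$ on its vertical sides by \eqref{3.7}. Hence
$v$ is bounded on all four sides by the harmonic function
\[
\frac u4+\frac u{4t^2}\bigl[(y-y_0)^2+t^2-(x+\beta)^2\bigr].
\]
The maximum principle gives $v(s_0)\leq u/2$.
\end{proof}

Iteration now yields the estimate we are after.

\begin{theorem}\label{T3.3}
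Let $0<\rho\leq\frac14$ and $c=(\rho/400)^2$. There is a constant $B$,
depending only on $m$ and $\rho$, with the following property. If $E_k$
are analytic solutions of \eqref{2.3} near $\{e^s\mid\abs s\leq\rho\}$ and
\begin{equation}\label{3.9}
\abs{A_k}+\norm{E_k}_\rho=O(e^{ck/2}),
\end{equation}
then, for all large $N$,
\begin{equation}\label{3.10}
\sup_kw_k\norm{E_k}_{\rho/2}\leq
B\Bigl(\sup_kw_k\abs{A_k}+e^{-cN}\Bigr).
\end{equation}
\end{theorem}

{\it Remarks.} 1. It is essential below that $B$ does not grow with $N$.

\smallskip
2. The prototype is M.~Riesz's lemma \cite{Rie}, by which a power series
with bounded coefficients has bounded normalized remainders near a regular
point of the unit circle. Agmon \cite{Agm} and Breuer--Simon \cite{BS} used
such bounds to detect singularities. The Gaussian weight allows us to
treat sequences $A_k$ that decay, or fluctuate, at an arbitrary
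subexponential rate.

\smallskip
3. The iteration is modeled on Domar's approach \cite{Dom} to the
Levinson--Sj\"oberg $\log\log$ theorem.

\begin{proof}
Choose $u_*\geq u_1$, depending only on $m$ and $\rho$, so that
\[
4\sum_{j=0}^\infty\exp\Bigl(-\frac{2^ju_*}{48m}\Bigr)\leq\frac\rho5.
\]
Put $S=\sup_kw_k\abs{A_k}+e^{-cN}$ and $M(r)=\sup_kw_k\norm{E_k}_r$. Take
$N$ so large that $2cN\geq u_*$ and Proposition~\ref{P3.1} applies to
$X_k=\abs{A_k}+\norm{E_k}_\rho$. By part (i) of that proposition, $S$ is
finite and
\[
M(\rho)\leq e^{cN}\leq e^{2cN}S.
\]
By part (ii), $w_k\norm{E_k}_\rho\leq S$ when $\abs{k-N}\geq N/4$. Together
with Proposition~\ref{P3.2}, this shows that
\begin{equation}\label{3.11}
M(r)\leq e^uS\quad\Longrightarrow\quad M(r-4t(u))\leq e^{u/2}S
\end{equation}
whenever $u\geq u_*$ and $4t(u)<r\leq\rho$.

Let $v_i=2^{1-i}cN$, and let $I$ be the last index with $v_I\geq u_*$.
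Then
\[
\sum_{i=0}^I4t(v_i)\leq16\sqrt{2c}\,\sum_{i=0}^\infty2^{-i/2}+\frac\rho5
\leq80\sqrt c+\frac\rho5<\frac\rho2.
\]
We may therefore start from $r=\rho$ and apply \eqref{3.11} with
$u=v_0,\dots,v_I$ in turn. Since $v_I/2<u_*$, the result is
$M(\rho/2)\leq e^{u_*}S$.
\end{proof}

\section{Poles and Meromorphic Continuation}\label{s4}

So far the location of the poles has played no role. It enters through an
inequality that points in the opposite direction to \eqref{3.10}. Note that
each pole of $\pi_n$ is a zero of $Q_n$ of at least the same multiplicity.

\begin{proposition}\label{P4.1}
Let $0<r\leq\frac14$ and $0<\veps\leq1$. Suppose $Q_n$ and $Q_{n+1}$ each
have at least $\lambda$ zeros in $\abs{z-1}\leq\veps$, where
$\lambda>\deg h$. If $E_n$ and $E_{n+1}$ are analytic near
$\{e^s\mid\abs s\leq r\}$ and obey \eqref{2.3}, then
\begin{equation}\label{4.1}
\abs{A_n}\leq C_r\,\veps\,\bigl(\norm{E_n}_r+\norm{E_{n+1}}_r\bigr).
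\end{equation}
\end{proposition}

\begin{proof}
Let $Q$ be $Q_n$ or $Q_{n+1}$, and write
$Q=T\prod_{i=1}^\lambda(z-\zeta_i)$ with $\abs{\zeta_i-1}\leq\veps$. Since
$\abs{\zeta_i}\leq2$, long division shows $\norm T\leq C$. Every derivative
of $\prod_i(z-\zeta_i)$ of order less than $\lambda$ is at most $C\veps$ in
modulus at $z=1$. Thus
\[
\abs{Q^{(j)}(1)}\leq C\veps,\qquad0\leq j<\lambda.
\]
Divide \eqref{2.3} by $z^{m+1}$, differentiate $d=\deg h$ times, and set
$z=1$. The right side becomes $d!\,A_n$. On the left, apply Leibniz's rule,
and use Cauchy's estimates for the derivatives of $E_n$ and $E_{n+1}$.
\end{proof}

\begin{theorem}\label{T4.2}
For $0<\eta\leq\frac14$, there is $\veps_1=\veps_1(m,\eta)>0$ such that if
$\pi_n$ has a pole in $\abs{z-1}\leq\veps_1$ for all large $n$, then
\begin{equation}\label{4.2}
A_n=O(e^{\eta n}).
\end{equation}
In particular, $f$ continues meromorphically to $\abs z<e^{-\eta}$.
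\end{theorem}

{\it Remark.} For a convergent pole, continuation up to the circle through
the limit goes back to \cite{Gon}. We give a proof because we need
$\veps_1$ to be independent of $f$. The choice of $n$ below is the familiar
device of the maximal term.

\begin{proof}
If \eqref{4.2} fails, there are arbitrarily large $n$ with
\[
\abs{A_n}e^{-\eta n}\geq1+\abs{P_0},\qquad
\abs{A_k}e^{-\eta k}\leq\abs{A_n}e^{-\eta n}\quad\text{for }k\leq n.
\]
(Recall that $P_0$ is a constant.) Let $\nu$ be $n$ or $n+1$. For
$\abs s\leq\eta/2$ and $1\leq j\leq\nu$,
\[
\abs{z^{-j}A_{\nu-j}}\leq e^\eta\abs{A_n}e^{-j\eta/2},\qquad
\abs{z^{-\nu}P_0}\leq e^\eta\abs{A_n}.
\]
Apply \eqref{2.7}, with $L=\nu$, to the solution \eqref{2.4}. Then
\eqref{2.9}, on disks of radius $\eta/4$, gives
$\norm{F_\nu}_{\eta/4}\leq C_\eta\abs{A_n}$. By Proposition~\ref{P4.1} with
$h=1$ and $\lambda=1$,
\[
0<\abs{A_n}\leq C_\eta\,\veps_1\abs{A_n},
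\]
which is false for small $\veps_1$. The last assertion follows from
Proposition~\ref{P2.2}.
\end{proof}

\section{Poles and Singular Points}\label{s5}

We can now play \eqref{3.10} against \eqref{4.1}.

\begin{theorem}\label{T5.1}
For $m\geq1$ and $0<\rho\leq\frac14$, there is $\veps=\veps(m,\rho)>0$ with
the following property. Let $f$ be a formal power series, $a\neq0$, and
$\lambda\geq1$. Suppose that, for all large $n$, $\pi_n$ has at least
$\lambda$ poles in $\abs{z-a}\leq\veps\abs a$. Then
\begin{itemize}
\item[{\rm(i)}] $f$ converges near $0$ and continues meromorphically to
$\abs z<(1-\rho)\abs a$, with at most $m-\lambda$ poles there;
\item[{\rm(ii)}] this function has no meromorphic continuation to
\[
\Delta=\{z\mid\abs{z-a}<2\rho\abs a\}
\]
with fewer than $\lambda$ poles in $\Delta$.
\end{itemize}
\end{theorem}

{\it Remarks.} 1. For $\lambda=1$, (ii) says that $f$ has no analytic
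continuation to $\Delta$.

\smallskip
2. No normality of the Pad\'e table is assumed.

\smallskip
3. Both counts are sharp. Take a rational function with exactly $m$ poles,
$\lambda$ of them at $a$ and the others near $0$ but different from $0$.
Then $\pi_n=f$ for large $n$.

\begin{proof}
Replacing $f(z)$ by $f(az)$, we may suppose $a=1$. Let $c$ and $B$ be as
in Theorem~\ref{T3.3}, and let $\eta=c/8$. We take
$\veps\leq\min(\veps_1(m,\eta),\rho/2)$. Two more restrictions on $\veps$,
involving only $m$ and $\rho$, will appear below.

\smallskip
(i) By Theorem~\ref{T4.2}, $A_n=O(e^{\eta n})$, and $f$ is meromorphic in
$\abs z<e^{-\eta}$, where $e^{-\eta}>1-\rho$. Any limit point $Q$ of
$\{Q_n\}$ has at least $\lambda$ zeros in $\abs{z-1}\leq\veps$, and so at
most $m-\lambda$ zeros in $\abs z<1-\rho$. Proposition~\ref{P2.2} gives the
bound on the number of poles.

\smallskip
(ii) Suppose there is such a continuation. Let $h$ be the monic polynomial
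whose zeros are its poles in $\Delta$. Then $\deg h<\lambda\leq m$, and the
functions $E_n$ of \eqref{2.5} are analytic in $\Delta$. The set $\Delta$
contains $\{e^s\mid\abs s\leq5\rho/4\}$. Its intersection with a disk
$\abs z<R$, $R\geq1-\rho$, is connected. Hence, whenever
Proposition~\ref{P2.2} applies with such an $R$, the two continuations
agree on the intersection and \eqref{2.10} holds there.

We begin by checking \eqref{3.9}. Let $\abs{s_0}\leq\rho$, and consider the
disk $\abs{s-s_0}\leq\eta$. If $\Real s_0\leq-3\eta$, then on this disk
\[
\abs{z^jA_{n+j}}=O(e^{\eta n}e^{-\eta j}),
\]
so \eqref{2.10} and \eqref{2.9} give $E_n(e^{s_0})=O(e^{\eta n})$. If
$\Real s_0\geq-3\eta$, then on the disk, for $1\leq j\leq n$,
\[
\abs{z^{-j}A_{n-j}}=O(e^{4\eta n}e^{-3\eta(n-j)}),\qquad
\abs{z^{-n}P_0}=O(e^{4\eta n}).
\]
So \eqref{2.7} with $L=n$ and \eqref{2.9} give
$F_n(e^{s_0})=O(e^{4\eta n})$. Since $E_n=z^{-n}Q_n\,hf+hF_n$ and $hf$ is
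bounded on $\{e^s\mid\abs s\leq\rho\}$, the same bound holds for
$E_n(e^{s_0})$. These estimates are uniform in $s_0$, and $4\eta=c/2$. This
proves \eqref{3.9}.

Next we show that $A_n$ decays exponentially. Let $N$ be large, and put
\[
S=\sup_kw_k\abs{A_k},\qquad M=\sup_kw_k\norm{E_k}_{\rho/2}.
\]
Both are finite. If $\abs{k-N}\leq N/4$, then $w_k\leq3w_{k+1}$, so
Proposition~\ref{P4.1} gives $w_k\abs{A_k}\leq C_\rho\veps M$. For the
other $k$, Proposition~\ref{P3.1} gives $w_k\abs{A_k}\leq e^{-cN}$. By
Theorem~\ref{T3.3},
\[
S\leq C_\rho\veps M+e^{-cN}\leq C_\rho B\veps\,(S+e^{-cN})+e^{-cN}.
\]
We require $C_\rho B\veps\leq\frac12$. Then $S\leq3e^{-cN}$. Since $w_N=1$,
\begin{equation}\label{5.1}
\abs{A_N}\leq3e^{-cN}\qquad\text{for all large }N.
\end{equation}
Thus Proposition~\ref{P2.2} and \eqref{2.10} hold with $R=e^c$.

If $A_n=0$ for all large $n$, then $\pi_n=f$ for all large $n$. In that
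case $f$ has at least $\lambda$ poles in $\Delta$, contrary to our
assumption. Otherwise, since $\abs{A_n}e^{cn/2}\to0$, there are arbitrarily
large $n$ with $A_n\neq0$ and
\[
\abs{A_k}\leq\abs{A_n}e^{-c(k-n)/2}\qquad\text{for }k\geq n.
\]
For such an $n$, for $\nu=n$ or $n+1$, and for $\abs s\leq c/4$, we have
$\abs{z^jA_{\nu+j}}\leq\abs{A_n}e^{-cj/4}$. By \eqref{2.10} and
\eqref{2.9}, $\norm{E_\nu}_{c/8}\leq C_\rho\abs{A_n}$. Now
Proposition~\ref{P4.1} gives
\[
0<\abs{A_n}\leq C_\rho\,\veps\abs{A_n}.
\]
Our last restriction on $\veps$ is that $C_\rho\veps<1$ here, and we have a
contradiction.
\end{proof}

Letting $\rho\to0$ gives Gonchar's conjecture, with multiplicities.

\begin{corollary}\label{C5.2}
Let $f$ be a formal power series and $m\geq1$. Suppose $\lambda\geq1$
poles of $\pi_n$ tend to $a\neq0$ as $n\to\infty$. Then $f$ converges near
$0$ and continues meromorphically to $\abs z<\abs a$, with at most
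$m-\lambda$ poles there. The point $a$ is singular. More precisely, either
$f$ has a pole of order at least $\lambda$ at $a$, or $f$ has no
meromorphic continuation to a neighborhood of $a$.
\end{corollary}

\begin{proof}
Theorem~\ref{T5.1} applies for every $\rho\in(0,\frac14]$, so its part (i)
gives the first assertion. Suppose $f$ continued meromorphically to a
neighborhood of $a$, and were regular at $a$ or had a pole of order less
than $\lambda$ there. For small $\rho$, the disk $\Delta$ would lie in this
neighborhood and contain no other pole. This contradicts part (ii).
\end{proof}

\section{Connection to the Results of Fabry and Suetin}\label{s6}

We close by showing how (a) and (c) of Section~\ref{s1} fit into the above.
By \eqref{1.2}, the case $m=1$ of Corollary~\ref{C5.2} is Fabry's theorem.
For the theorem of \cite{Sue}, let $R_j(f)$ be the radius of the largest
disk about $0$ in which $f$ is meromorphic with at most $j$ poles.

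\begin{corollary}[Suetin]\label{C6.1}
Suppose $\pi_n$ has $m$ poles for all large $n$, and they converge to
nonzero limits $a_1,\dots,a_m$. Let $R=\max_j\abs{a_j}$. Then
$R_{m-1}(f)=R$, and every $a_j$ is a singular point of $f$. The poles of
$f$ in $\abs z<R$ are exactly the $a_j$ with $\abs{a_j}<R$, with the same
multiplicities.
\end{corollary}

\begin{proof}
Rescale so that one of the $a_j$ of modulus $R$ equals $1$. Every limit
point of $\{Q_n\}$ is a constant multiple of $Q=\prod_j(z-a_j)$. By
Theorem~\ref{T4.2}, used for every small $\eta$, and
Proposition~\ref{P2.2}, $Qf$ is analytic in $\abs z<1$. In particular,
$R_{m-1}(f)\geq1$. By Corollary~\ref{C5.2}, each $a_j$ is singular, and if
$f$ is meromorphic at $a_j$, its order there is at least the multiplicity
of $a_j$ as a zero of $Q$. This identifies the poles in $\abs z<1$. It also
shows that $f$ would have at least $m$ poles in any larger disk of
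meromorphy, so $R_{m-1}(f)=1$.
\end{proof}

In this deduction, convergence of all the poles serves only to count the
poles of $f$. That a given limit is singular follows from the poles that
approach that limit, whatever the others do.

Our results concern one row at a time. The constant $\veps(m,\rho)$ has not
been optimized and, as obtained here, deteriorates as $m$ grows. We make no
claim about diagonal sequences.

\end{document}
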